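\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\heis}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\pn}[1]{|\!|\!|#1|\!|\!|}

\title[Local smoothing for sub-Laplacians]{Sharp local smoothing estimates for sub-Laplacians\\ in Heisenberg, $H$-type and M\'etivier groups}
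\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local smoothing estimates for the wave equation on the Heisenberg group $\heis^d$, with the optimal number of derivatives up to the endpoint, for $p\ge 2(2d+1)/(2d-1)$. Up to that endpoint, this confirms a conjecture of M\"uller, Niedorf, Seeger and Stovall. We obtain the same regularity on all $H$-type groups and on all M\'etivier groups. As consequences we get sharp local smoothing for the Schr\"odinger equation, even when it has no dispersion, and sharp Bochner--Riesz theorems in new ranges.

The proof combines decoupling for cones with flat directions with a long time estimate for wave packets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At a fixed time, a solution of the wave equation in $\R^n$ may lose $(n-1)|\frac12-\frac1p|$ derivatives in $L^p$. The loss is caused by focusing, and a wave can only focus briefly. Sogge \cite{So91} conjectured that for $p\ge 2n/(n-1)$ an integration in time recovers almost $1/p$ derivatives. That is, the solution with data $(u_0,v_0)$ should satisfy
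\begin{equation}\label{eq:LS}
\|u\|_{L^p_{t\in[0,1]}L^p}\le C\big(\|u_0\|_{L^p_s}+\|v_0\|_{L^p_{s-1}}\big)
\end{equation}
whenever $s$ is larger than
\begin{equation}\label{eq:sp}
s(p):=(n-1)\Big(\frac12-\frac1p\Big)-\frac1p .
\end{equation}
This \emph{local smoothing} conjecture implies the Bochner--Riesz and Fourier restriction conjectures. It was first proved for large $p$ in the plane by Wolff \cite{Wo00}. It was later proved for $p\ge2(n+1)/(n-1)$ by Bourgain and Demeter \cite{BD15}, and in the full planar range by Guth, Wang and Zhang \cite{GWZ20}.

For the sub-Laplacian $\Delta_H$ of the Heisenberg group, space-time estimates are much harder to come by. The Schr\"odinger equation has solutions that travel along the centre without dispersing, and waves decay only like $|t|^{-1/2}$ in every dimension \cite{BGX00}. There is no Stein--Tomas theorem \cite{Mu90}. Bahouri, Barilari and Gallagher \cite{BBG21}, for radial data, and Barilari and Flynn \cite{BF25}, for general data and on $H$-type groups, found a substitute: Strichartz estimates for both equations in mixed norms. On the Heisenberg group these norms are necessarily $L^\infty$ in the vertical variable.

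It is then natural to ask how much an integration in time gains in the ordinary spaces $L^p$. We show that for $p$ above an explicit exponent the gain is the full Euclidean one, with $n$ the topological dimension. Throughout, $L=-\Delta_H$ and $\|f\|_{L^p_s}=\|(1+L)^{s/2}f\|_{p}$.

\subsection{The Heisenberg group}
Consider on $\heis^d$, which has dimension $n=2d+1$, the problem
\begin{equation}\label{eq:wave}
\begin{cases}
\partial_t^2u-\Delta_Hu=0\\
(u,\partial_tu)|_{t=0}=(u_0,v_0).
\end{cases}
\end{equation}

\begin{theorem}\label{t:heis}
Let $2\frac{2d+1}{2d-1}\le p<\infty$. Then the solutions of \eqref{eq:wave} on $\heis^d$ satisfy \eqref{eq:LS} for every $s>s(p)$. The estimate is false for $s<s(p)$.
\end{theorem}

M\"uller, Niedorf, Seeger and Stovall \cite{MNSS26} recently proved a frequency localized estimate with $s(p)$ derivatives in the weaker norm $L^p(\heis^d;L^2_t)$, for $p>2\frac{2d+2}{2d-1}$. They conjectured that $L^2_t$ can be replaced by $L^p_t$ for large $p$. Theorem~\ref{t:heis} proves this, up to an arbitrarily small loss of derivatives, in a larger range of $p$ than theirs.

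\subsection{$H$-type and M\'etivier groups}
Let $G$ be a Carnot group of step two with Lie algebra $\fg=\fh\oplus\fv$. Fix scalar products on $\fh$ and $\fv$, and define $J_\mu:\fh\to\fh$ by $J_\mu x\cdot x'=\mu\cdot[x,x']$. The group is a \emph{M\'etivier group} if $J_\mu$ is invertible for all $\mu\ne0$, and it is of \emph{$H$-type} if $J_\mu^2=-|\mu|^2I$. We write
\[
\dim\fh=2d,\qquad \dim\fv=m,\qquad n=2d+m .
\]
On a M\'etivier group $m<2d$, since for $x\neq0$ the map $\mu\mapsto J_\mu x\in x^\perp$ is injective. Set
\[
p_*=2\,\frac{2d+1}{2d-1},\qquad
p_G=\begin{cases}p_*&\text{if $G$ is of $H$-type or $m\le d$,}\\[2pt]
2+\dfrac2{2d-m}&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{t:main}
Let $G$ be a M\'etivier group and $p_G\le p<\infty$. Then the solutions of \eqref{eq:wave} on $G$ satisfy \eqref{eq:LS} for every $s>s(p)$. The estimate is false for $s<s(p)$.
\end{theorem}

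Theorem~\ref{t:heis} is a special case. By Adams' theorem on vector fields on spheres, $m>d$ is possible only for $(2d,m)=(4,3),(8,5),(8,6),(8,7)$. So $p_G=p_*$ apart from these four cases. The exponent $p_*$ is the critical one in the Koch--Ricci estimates \cite{KR07} for the twisted Laplacian, on which \cite{BF25} relies.

\begin{remark}
Interpolation with $p=2$ gives a gain over the fixed time loss for every $2<p<\infty$. We do not treat the endpoint $s=s(p)$, and we do not claim that $p_G$ is the smallest exponent for which the full gain holds.
\end{remark}

\subsection{On the Schr\"odinger equation}
The same range of exponents works for
\begin{equation}\label{eq:sch}
i\partial_tu-\Delta_Hu=0,\qquad u|_{t=0}=u_0 .
\end{equation}

\begin{theorem}\label{t:sch}
Let $G$ be a M\'etivier group and $p_G\le p<\infty$. The solutions of \eqref{eq:sch} satisfy
\begin{equation}\label{eq:LSsch}
\|u\|_{L^p([0,1]\times G)}\le C\|u_0\|_{L^p_\alpha}\qquad\text{if}\quad \alpha>2n\Big(\frac12-\frac1p\Big)-\frac2p .
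\end{equation}
The estimate is false for $\alpha$ below this value.
\end{theorem}

The threshold is the Euclidean one \cite{Ro08}. In particular, the travelling waves of \cite{BGX00}, which rule out Strichartz estimates in $L^q_tL^p(\heis^d)$ beyond Sobolev embedding, do not reduce local smoothing.

\subsection{Link with the Fourier restriction}
Sharp $L^p$ multiplier theorems are usually derived from Stein--Tomas estimates. For sub-Laplacians that route is limited by the dimension $m$ of the centre. Local smoothing gives instead a range governed by the horizontal dimension.

\begin{corollary}\label{c:mult}
Let $G$ be a M\'etivier group, and let $1<p\le p_G'$ or $p_G\le p<\infty$. If $F$ is supported in $[\frac12,2]$ and $\alpha>n|\frac12-\frac1p|$, then
\[
\sup_{t>0}\|F(t\sqrt L)\|_{p\to p}\le C\|F\|_{H^\alpha(\R)} .
\]
The Bochner--Riesz means $(1-tL)_+^\delta$ are uniformly bounded on $L^p(G)$ for $\delta>n|\frac12-\frac1p|-\frac12$.
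\end{corollary}

The tool from restriction theory that we use is decoupling. It is naturally stated in terms of a wave packet norm at frequency $N$,
\begin{equation}\label{eq:norm}
\pn h_p=\Big(\sum_j\sum_\theta\big\|P_\theta\big(\eta\,h(g_j\,\cdot)\big)\big\|_p^p\Big)^{1/p}.
\end{equation}
Here $\eta$ is a cutoff near the identity, $\{g_j\}$ is a net in $G$, and the $P_\theta$ are Euclidean Fourier projections onto sectors of aperture $N^{-1/2}$. The precise choices, and a small constant $c>0$, are fixed in Section~\ref{ss:norm}. We write $D_z$ for $-i$ times the gradient in the vertical variable. The proof rests on two estimates. The first concerns short times.

\begin{proposition}\label{p:short}
Let $p_*\le p<\infty$ and $\eps,M>0$, and let $N$ be large. Let $S(t)$ be either $\cos(t\sqrt L)$ or $N\sin(t\sqrt L)/\sqrt L$. If $h\in L^2\cap L^p$ has joint spectrum in $\{N/2\le\sqrt L\le2N,\ |D_z|\le2N\}$, then
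\[
\|S(t)h\|_{L^p([0,c]\times G)}\lesssim N^{s(p)+\eps}\pn h_p+N^{-M}\|h\|_p .
\]
\end{proposition}

The second concerns long times. For real smooth $\chi,\psi$ supported in $[\frac12,2]$, put
\[
M_t=e^{it\sqrt L}\chi(\sqrt L/N)\psi(|D_z|/N),\qquad
\gamma=\begin{cases}m/2&\text{if $G$ is of $H$-type,}\\ m-\frac12&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{p:long}
There is $C_0$ such that, for all $2\le p\le\infty$, $N\gtrsim1$ and $t\in\R$,
\[
\pn{M_tf}_p+N^{-C_0}\|M_tf\|_p\lesssim(1+|t|)^{\gamma(1-2/p)}\|f\|_p .
\]
\end{proposition}

The first term has no loss in $N$, and $\gamma$ is strictly smaller than $(n-1)/2$. These two facts allow us to handle the geodesics that spiral many times in unit time.

\subsection{Link with the literature}
The fixed time loss $(n-1)|\frac12-\frac1p|$ is due to M\"uller and Stein \cite{MSt99} on $\heis^d$, to M\"uller and Seeger \cite{MSe15} on $H$-type groups, and to Martini and M\"uller \cite{MM24} on M\'etivier groups. The dilation that turns large vertical frequencies into long times is used in \cite{MM24}. The periodicity of the flow of $L/|D_z|$ on $H$-type groups underlies \cite{MSt99,MSe15}.

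Corollary~\ref{c:mult} was known on $\heis^d$ for $p\le2\frac{2d+2}{2d+5}$ \cite{MNSS26}. On $H$-type groups, and on M\'etivier groups with $(2d,m)\ne(8,6),(8,7)$, Niedorf \cite{Ni24,Ni25} proved it for $p\le2\frac{m+1}{m+3}$. Note that $m=O(\log d)$, while $p_*'=2\frac{2d+1}{2d+3}$. Extending the range on these two classes of groups is among the open problems listed in \cite{MNSS26}.

Decoupling for Fourier integral operators was developed by Beltran, Hickman and Sogge \cite{BHS20}, from whom we take the idea of freezing the phase at successive scales. Their theorem needs $n-1$ nonvanishing principal curvatures, and our cones have only $2d-1$. Degenerate cones with at least three nonvanishing curvatures were treated by another method in \cite{LS13}. The norm \eqref{eq:norm} is modelled on the Hardy spaces for Fourier integral operators \cite{Sm98,HPR20}, whose connection with decoupling was observed by Rozendaal \cite{Ro22}. We use throughout the sector decomposition of Seeger, Sogge and Stein \cite{SSS91}.

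\subsection{Plan of the paper}
Section~\ref{s:prel} fixes notation and collects known tools. Sections~\ref{s:long} and~\ref{s:short} prove Propositions~\ref{p:long} and~\ref{p:short}. Section~\ref{s:wave} derives the wave estimate. Section~\ref{s:sch} treats the Schr\"odinger equation, sharpness and multipliers. Two microlocal lemmas are proved in Appendix~\ref{s:app}.

\section{Preliminaries}\label{s:prel}

We call a quantity \emph{negligible} if it is $O(N^{-M})$ for every $M$. It suffices to prove our estimates for Schwartz data.

\subsection{The sub-Laplacian}
We identify $G$ with $\R^n=\R^{2d}\times\R^m$, with points $g=(x,z)$ and product
\[
(x,z)(x',z')=\big(x+x',\,z+z'+\tfrac12[x,x']\big).
\]
We write $\widehat f(\zeta)$, $\zeta=(\xi,\mu)$, for the Euclidean Fourier transform, and $f^\mu(x)$ for the transform in $z$ alone. Then $(Lf)^\mu=L^\mu f^\mu$, where
\[
L^\mu=|\Pi^\mu|^2,\qquad \Pi^\mu=D_x+\tfrac12J_\mu x,\qquad [\Pi^\mu_j,\Pi^\mu_k]=i(J_\mu)_{jk}.
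\]
The commutation relations give $L\gtrsim|D_z|$. On an $H$-type group, the spectrum of $L^\omega$ for $|\omega|=1$ is $d+2\mathbb N$. The dilations $(x,z)\mapsto(kx,k^2z)$ rescale $\sqrt L$ by $k$ and $D_z$ by $k^2$.

We use two classical facts. By Hulanicki's theorem \cite{Hu84}, the map from $F$ to the convolution kernel of $F(L)$ is continuous from $\cS(\R)$ to $\cS(G)$. Solutions of \eqref{eq:wave} propagate at speed at most one for the Carnot--Carath\'eodory distance \cite{Me86}.

\subsection{Sectors}
An \emph{$(N,\rho)$-symbol} on $\R^k$ is a function $A$ supported where $|\zeta|\approx N$ and $|\zeta/|\zeta|-e|\lesssim\rho$, for some unit vector $e$, such that
\[
|(e\cdot\partial)^j\partial^\alpha A|\lesssim N^{-j}(N\rho)^{-|\alpha|}\qquad\text{for all } j,\alpha .
\]
The following facts come from integration by parts and Euler's identity, as in \cite{SSS91}.
\begin{itemize}
\item[(S1)] The inverse Fourier transform of $A$ is $O\big(N^k\rho^{k-1}(1+N|e\cdot y|+N\rho|y|)^{-M}\big)$ for every $M$. In particular it is $O(1)$ in $L^1$.
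\item[(S2)] Let $\Phi$ be real and homogeneous of degree one. Suppose that $|\partial^\alpha\Phi|\lesssim N^{-1}\rho^{-|\alpha|}$ for $|\alpha|\ge2$ at the unit vectors of the sector. Then $e^{i(\Phi(\zeta)-\nabla\Phi(e)\cdot\zeta)}A(\zeta)$ is an $(N,\rho)$-symbol.
\end{itemize}
Each bound in these conclusions depends polynomially on finitely many constants in the hypotheses.

\subsection{The wave packet norm}\label{ss:norm}
Let $B$ be the Carnot--Carath\'eodory ball of radius $c$ about the identity, and $kB$ the ball of radius $kc$. The constant $c$ is small and depends only on $G$. Let $\{g_j\}$ be a maximal $c$-separated set, so that the balls $g_jB$ cover $G$ and the balls $g_j(5B)$ have bounded overlap. Let $\eta\in C_c^\infty(4B)$ be equal to $1$ on $3B$.

Let $\Theta\in C_c^\infty(\{\xi\ne0\})$ be equal to $1$ near
\[
\Gamma=\{\tfrac15\le|\xi|\le5,\ |\mu|\le3\}.
\]
Let $\{\psi_\theta\}$ be a standard homogeneous partition of unity on $\R^n\setminus\{0\}$, subordinate to boundedly overlapping caps $\theta$ of radius $N^{-1/2}$. We set $P_\theta=\Theta(D/N)\psi_\theta(D)$, whose multiplier is an $(N,N^{-1/2})$-symbol. This completes the definition \eqref{eq:norm}. Plancherel's theorem for $p=2$, (S1) for $p=\infty$, and interpolation give
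\begin{equation}\label{eq:trivial}
\pn h_p\lesssim\|h\|_p,\qquad 2\le p\le\infty .
\end{equation}

\subsection{Decoupling}
Put $\ell=2d-1$, so that $p_*=2(\ell+2)/\ell$ and $\ell+m=n-1$. Let $q$ be a quadratic polynomial on $\R^\ell$ with bounded coefficients and uniformly definite Hessian. Let $\alpha'$ run over a bounded $K^{-1}$-separated subset of $\R^\ell$. The theorem of Bourgain and Demeter \cite{BD15} states the following. If $F_{\alpha'}$ has Fourier support in
\begin{equation}\label{eq:cap}
\{(\alpha,\sigma)\in\R^\ell\times\R:\ |\alpha-\alpha'|\lesssim K^{-1},\ |\sigma-q(\alpha)|\lesssim K^{-2}\},
\end{equation}
then for $p\ge p_*$ and $\eps>0$
\begin{equation}\label{eq:BD}
\Big\|\sum F_{\alpha'}\Big\|_p\lesssim_\eps K^{\frac\ell2-\frac{\ell+2}p+\eps}\Big(\sum\|F_{\alpha'}\|_p^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{l:dec}
Let $\alpha'$ be as above, and let $\beta'$ run over $O(K^m)$ points of $\R^m$ that are $K^{-2}$-separated. Let $F_{\alpha',\beta'}$ be functions on $\R^{n+1}$, with frequency variables $(\alpha,\sigma,\beta,\Xi_1)\in\R^\ell\times\R\times\R^m\times\R$. Assume that on the Fourier support of $F_{\alpha',\beta'}$ we have $|\beta-\beta'|\lesssim K^{-2}$, and $(\alpha,\sigma)$ lies in \eqref{eq:cap} for a polynomial $q=q_{\beta'}$ as above. Then for $p\ge p_*$
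\[
\Big\|\sum F_{\alpha',\beta'}\Big\|_p\lesssim_\eps K^{2s(p)+\eps}\Big(\sum\|F_{\alpha',\beta'}\|_p^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
Let $Q_{\beta'}$ be smooth Fourier projections onto the regions $|\beta-\beta'|\lesssim K^{-2}$. The map $(F_{\beta'})\mapsto\sum Q_{\beta'}F_{\beta'}$ has norm $O(1)$ from $\ell^2L^2$ to $L^2$, and $O(K^m)$ from $\ell^\infty L^\infty$ to $L^\infty$. So separating the $\beta'$ in $\ell^p$ costs $K^{m(1-2/p)}$. For fixed $\beta'$, apply \eqref{eq:BD} and H\"older's inequality in $\alpha'$ with the remaining $m+1$ physical variables frozen, and then integrate in those variables. This costs $K^{\ell(1-2/p)-2/p+\eps}$. Finally, $(\ell+m)(1-\frac2p)-\frac2p=2s(p)$.
\end{proof}

\section{Long times: Proof of Proposition~\ref{p:long}}\label{s:long}

In this section $\mu=r\omega$ with $r=|\mu|$, and $\cN=L/|D_z|$ is the operator acting as $L^\mu/r$ on $f^\mu$. The idea is to write $M_t$ as a superposition of the flows of $\cN$ and $|D_z|$, whose action on wave packets is explicit.

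\begin{definition}
A \emph{packet} at frequency $N$ is a function $w$ on $G$ of the form
\begin{equation}\label{eq:packet}
w^\mu(x)=r^de^{ira\cdot x}\varphi(r^{1/2}x,\mu),
\end{equation}
where $a\in\R^{2d}$, $|a|\lesssim1$, and $\mu\mapsto\varphi(\cdot,\mu)$ is an $(N,N^{-1/2})$-symbol on $\R^m$ with values in $\cS(\R^{2d})$.
\end{definition}

The estimates below involve only finitely many seminorms of $\varphi$. In the representation \eqref{eq:packet}, $\Pi^\mu$ acts on $\varphi$ as $ra+r^{1/2}\Pi^\omega$. Hence
\begin{equation}\label{eq:Nact}
\cN\ \text{ acts on }\varphi\text{ as }\ |r^{1/2}a+\Pi^\omega|^2=r|a|^2+2r^{1/2}a\cdot\Pi^\omega+L^\omega .
\end{equation}

\begin{lemma}\label{l:flow}
For every packet $w$ and all $b,b'\in\R$,
\[
\big\|e^{i(b\cN+b'|D_z|)}w\big\|_1\lesssim(1+|b|+|b'|)^{\gamma-1/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an exact formula.} Write $J=J_\omega$ and $\Pi=\Pi^\omega$. For $y\in\R^{2d}$ let $R(y)=e^{iy\cdot\Pi}$, that is, $R(y)\varphi(x)=e^{\frac i2y\cdot Jx}\varphi(x+y)$. The commutation relations give
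\begin{equation}\label{eq:comm}
R(-y)\,\Pi\,R(y)=\Pi-Jy,\qquad e^{ibL^\omega}\Pi\,e^{-ibL^\omega}=e^{2bJ}\Pi .
\end{equation}
Set $a_0=-J^{-1}a$ and $a_b=e^{-2bJ}a_0$. By \eqref{eq:comm},
\[
e^{ib|r^{1/2}a+\Pi|^2}=R(-r^{1/2}a_0)\,e^{ibL^\omega}R(r^{1/2}a_0)=R(-r^{1/2}a_0)\,R(r^{1/2}a_b)\,e^{ibL^\omega}.
\]
Together with \eqref{eq:Nact}, this yields
\begin{equation}\label{eq:exact}
\big(e^{i(b\cN+b'|D_z|)}w\big)^\mu(x)=r^d\,e^{i\Phi(x,\mu)}\,\varphi_b\big(r^{1/2}(x-x_b(\omega)),\mu\big),
\end{equation}
where $\varphi_b=e^{ibL^\omega}\varphi$, $x_b=a_0-a_b$ and
\[
\Phi(x,\mu)=r\Big(b'+a\cdot x-\tfrac12x_b\cdot Jx-\tfrac12a_b\cdot Ja_0\Big).
\]

\emph{Step 2: dependence on $\omega$.} By the M\'etivier condition, $J^{-1}$ is smooth in $\omega$. Since $e^{-2bJ}$ is orthogonal, Duhamel's formula shows that its derivatives of order $j$ in $\omega$ are $O((1+|b|)^j)$. The same then holds for $a_b$ and $x_b$.

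The operators $e^{ibL^\omega}$ are bounded on $\cS(\R^{2d})$ uniformly in $b$ and $\omega$. Indeed, they are unitary, they rotate $\Pi$, and they commute with $\widetilde\Pi=D_x-\frac12Jx$, while $x=J^{-1}(\Pi-\widetilde\Pi)$ and $D_x=\frac12(\Pi+\widetilde\Pi)$. The derivatives of $L^\omega$ in $\omega$ are differential operators with polynomial coefficients. So, again by Duhamel's formula, the derivatives of order $j$ of $e^{ibL^\omega}$ in $\omega$ are $O((1+|b|)^j)$ as operators on $\cS$.

\emph{Step 3: the $L^1$ bound.} Let $E=1+|b|+|b'|$ and $\rho=N^{-1/2}E^{-1}$. Split $\varphi$, by a partition of unity in $\omega$, into $O(E^{m-1})$ pieces supported in caps of radius $\rho$. Consider one piece, with centre $e$, and put
\[
W(x)=1+N^{1/2}|x-x_b(e)|.
\]
On the cap, $N^{1/2}(x_b(\omega)-x_b(e))$ is bounded, together with all its derivatives $(\rho\partial_\omega)^\alpha$. By Step 2, for fixed $x$ the function $\mu\mapsto\varphi_b(r^{1/2}(x-x_b(\omega)),\mu)$ is therefore an $(N,\rho)$-symbol, with constants $O(W(x)^{-M})$ for every $M$.

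The phase $\Phi$ is homogeneous of degree one in $\mu$. For $|\alpha|\ge2$ and $|\mu|=1$,
\[
|\partial_\mu^\alpha\Phi|\lesssim E^{|\alpha|}(1+|x|)\lesssim N^{-1}\rho^{-|\alpha|}W(x),
\]
because $x_b$ is bounded. By (S2) and (S1), the inverse Fourier transform in $\mu$ of this piece of \eqref{eq:exact} has $L^1_z$ norm $O(N^dW(x)^{-M})$. Its integral over $x\in\R^{2d}$ is $O(1)$. Summing the pieces gives the bound $E^{m-1}$.

If $G$ is of $H$-type, $e^{ib\cN}$ is $2\pi$-periodic and we may assume $|b|\le\pi$. Then $|\partial^\alpha_\mu\Phi|\lesssim1+|b'|+|x|$ for $|\mu|=1$. The same argument now works with $\rho=(N(1+|b'|))^{-1/2}$, and there are $O((1+|b'|)^{(m-1)/2})$ pieces.
\end{proof}

\begin{lemma}\label{l:packet}
For every packet $w$ at frequency $N$ we have $\|M_tw\|_1\lesssim(1+|t|)^\gamma$. Moreover,
\begin{equation}\label{eq:crude}
\|M_t\|_{1\to1}+\|M_t\|_{\infty\to\infty}\lesssim N^{C_0}(1+|t|)^\gamma .
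\end{equation}
\end{lemma}

\begin{proof}
Let $T=1+|t|$. We have $M_t=F(\cN,|D_z|)$, where
\[
F(\sigma,r)=e^{it\sqrt{\sigma r}}\chi(\sqrt{\sigma r}/N)\psi(r/N)
\]
is supported in $\sigma\approx r\approx N$. Let $\Lambda(\sigma,r)=1+(\sigma-|a|^2r)^2/N$. By \eqref{eq:Nact}, the operator $N^{-1/2}(\cN-|a|^2|D_z|)$ preserves the packets with parameter $a$. So $w'=\Lambda(\cN,|D_z|)w$ is a packet, and $M_tw=(F/\Lambda)(\cN,|D_z|)w'$.

Let $\rho=(NT)^{-1/2}$. Decompose $F/\Lambda=\sum_jF_j$ smoothly, with $F_j$ supported where $|\sigma/r-|a|^2-j\rho|\le\rho$. On this sector $\Lambda\approx\Lambda_j:=1+j^2/T$. The phase $t\sqrt{\sigma r}$ satisfies the hypothesis of (S2). Hence
\[
F_j=\Lambda_j^{-1}e^{i(b_j\sigma+b_j'r)}A_j,\qquad |b_j|+|b_j'|\lesssim T,
\]
where $A_j$ is an $(N,\rho)$-symbol on $\R^2$. Since $(N\rho)^{-1}\lesssim T$, (S1) gives
\[
\int|\widehat{F_j}(b,b')|\,(1+|b|+|b'|)^{\gamma-1/2}\,db\,db'\lesssim\Lambda_j^{-1}T^{\gamma-1/2}.
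\]
By Fourier inversion and Lemma~\ref{l:flow},
\[
\|M_tw\|_1\lesssim T^{\gamma-1/2}\sum_{j\in\mathbb Z}\Lambda_j^{-1}\lesssim T^\gamma .
\]

For \eqref{eq:crude}, let $\kappa$ be the convolution kernel of $\widetilde\chi(\sqrt L/N)\widetilde\psi(|D_z|/N)$, where $\widetilde\chi,\widetilde\psi\in C_c^\infty((\frac13,3))$ equal $1$ on $[\frac12,2]$. The kernel of $M_t$ is $M_t\kappa$. By Hulanicki's theorem and a partition of unity in $\omega$, $\kappa$ is a sum of $O(N^{(m-1)/2})$ functions of the form \eqref{eq:packet} with $a=0$. Each of their seminorms is bounded by a power of $N$. The first part gives the $L^1$ bound, and the $L^\infty$ bound follows because $M_t^*=M_{-t}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:long}]
The bound for $\|M_tf\|_p$ follows from \eqref{eq:crude} by interpolation with $L^2$. For bounded $N$ it gives the other bound too, by \eqref{eq:trivial}. So let $N$ be large. The linear map
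\[
f\mapsto\big(P_\theta(\eta\,(M_tf)(g_j\,\cdot))\big)_{j,\theta}
\]
is uniformly bounded from $L^2$ to $\ell^2L^2$. By interpolation and left invariance, it remains to prove
\begin{equation}\label{eq:Linf}
|P_\theta(\eta M_tf)(g)|\lesssim(1+|t|)^\gamma\|f\|_\infty\qquad\text{for all }g\text{ and }\theta.
\end{equation}
By \eqref{eq:crude}, we may ignore any negligible multiple of $\|M_tf\|_\infty$. By (S1), this disposes of the points $g\notin5B$. It also lets us replace $\eta$ by the function $\eta_N$ obtained by restricting $\widehat\eta$ to $|\zeta|\le N^{1/2}$.

For $g=(x,z)\in5B$ we can then write
\[
P_\theta(\eta_NM_tf)(g)=\int(M_tf)(gg')\,\overline{w(g')}\,dg' ,
\]
where $\widehat w$ is an $(N,N^{-1/2})$-symbol on $\R^n$. To see this, note that the factor $\eta_N$ averages translates of the multiplier of $P_\theta$ by at most $N^{1/2}$. Passing from $g+g'$ to $gg'$ composes the result with the linear change of variables $(\xi,\mu)\mapsto(\xi+\frac12J_\mu x,\mu)$, which is bounded with bounded inverse. Both operations preserve the class of symbols. So \eqref{eq:Linf} follows from $\|M_{-t}w\|_1\lesssim(1+|t|)^\gamma$.

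We have $M_{-t}w=0$ unless the support of $\widehat w$ meets $\{N/2\le|\mu|\le2N\}$. In that case the axis of its sector is spanned by a vector $(a,\omega_0)$ with $|\omega_0|=1$ and $|a|\lesssim1$, and $r\approx N$ on the support. The function $(\xi',\mu)\mapsto\widehat w(ra+r^{1/2}\xi',\mu)$ is supported in $|\xi'|\lesssim1$, and is an $(N,N^{-1/2})$-symbol in $\mu$ together with all its derivatives in $\xi'$. Fourier inversion in $\xi$ shows that $w$ is a packet. Lemma~\ref{l:packet} concludes the proof.
\end{proof}

\section{Short times: Proof of Proposition~\ref{p:short}}\label{s:short}

Near the identity and away from $\xi=0$, the wave propagator is a Fourier integral operator. Its phases are the homogeneous solutions of
\begin{equation}\label{eq:eik}
\partial_t\phi=\pm\big|\partial_x\phi+\tfrac12J_{\partial_z\phi}\,x\big|,\qquad \phi(0,g,\zeta)=g\cdot\zeta .
\end{equation}
They are smooth for small $(t,g)$ and for $\zeta$ in a conic neighbourhood of $\operatorname{supp}\Theta$. At $(t,g)=0$ we have $\partial_t\phi=\pm|\xi|$, so the associated cone is flat in the $m$ vertical directions. We consider the operators
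\begin{equation}\label{eq:T}
\mathcal Th(t,g)=\int e^{i\phi(t,g,\zeta)}A(t,g,\zeta/N)\,\widehat h(\zeta)\,d\zeta ,
\end{equation}
where $A$ ranges in a bounded subset of $C_c^\infty$, with support in $\{|t|\le2c\}\times5B$ times a fixed small neighbourhood of $\operatorname{supp}\Theta$.

\begin{lemma}\label{l:FIO}
For $p_*\le p<\infty$ and all $\eps,M>0$,
\[
\Big\|\sum_\theta\mathcal TP_\theta h\Big\|_{L^p(\R^{n+1})}\lesssim N^{s(p)+\eps}\Big(\sum_\theta\|P_\theta h\|_p^p\Big)^{1/p}+N^{-M}\|h\|_2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the scales.} After a finite partition of $A$ and a rotation of $\R^{2d}$, we may assume that $\xi_1\approx N$ on the support of the amplitude. Write
\[
\zeta=\xi_1(1,v),\qquad v=(v',v'')\in\R^\ell\times\R^m,\qquad |v|\lesssim1 .
\]
Let $K$ be an integer with $K\approx N^\eps$, where $\eps$ is small. Decompose $\widehat h$ smoothly into pieces supported in intervals of length $NK^{-2}$ in $\xi_1$. Only $O(K^2)$ pieces contribute, and the cutoffs are uniformly bounded on $L^p$ and commute with $P_\theta$. So at the cost of a factor $K^2$ we may assume that
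\begin{equation}\label{eq:radial}
\xi_1=\bar\xi\,(1+O(K^{-2}))\quad\text{on }\operatorname{supp}\widehat h,
\end{equation}
for a fixed $\bar\xi\approx N$.

Let $\delta_j=K^{-2-j}$, and let $j_*$ be the first index with $\delta_{j_*}<K^3N^{-1/2}$. Then $K^{j_*}\le N^{1/2}$ and $j_*\lesssim1/\eps$. A \emph{box of level $j$} is the product of a grid cube of side $\delta_j$ in $v'$ and a grid cube of side $\delta_j/K$ in $v''$. For a box $\tau$, let $h_\tau$ be the sum of the $P_\theta h$ over the caps $\theta$ whose centre lies in $\tau$. We claim that, if $\tau$ has level $j<j_*$ and $\tau'$ runs over the boxes of level $j+1$ contained in $\tau$, then
\begin{equation}\label{eq:step}
\|\mathcal Th_\tau\|_p\lesssim_\eps K^{2s(p)+\eps}\Big(\sum_{\tau'}\|\mathcal Th_{\tau'}\|_p^p\Big)^{1/p}+N^{-M}\|h\|_2
\end{equation}
for every $M$. Write $\delta=\delta_j$, so that $K^3N^{-1/2}\le\delta\le K^{-2}$.

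\emph{Step 2: straightening the central rays.} Let $v_\tau$ be the centre of $\tau$. We use the coordinates $(t,Y)$, where $Y=\partial_\zeta\phi(t,g,(1,v_\tau))$. Since $Y=g$ at $t=0$, this is a uniformly smooth change of variables if $c$ is small, and it changes $L^p$ norms by bounded factors. By Euler's identity,
\[
\phi=Y\cdot\zeta+\xi_1\Psi(t,Y,v-v_\tau),
\]
where $\Psi$ vanishes to second order at $v=v_\tau$. So all derivatives of $\Psi$ in $(t,Y)$ are $O(\delta^2)$ for $|v-v_\tau|\lesssim\delta$, and
\begin{equation}\label{eq:H}
\partial_t\Psi=H_{t,Y}(v-v_\tau)+O(\delta^3)
\end{equation}
for a quadratic form $H_{t,Y}$. At $(t,Y)=0$, by \eqref{eq:eik}, $\partial_t\Psi$ equals $\pm(1+|v'|^2)^{1/2}$ plus an affine function of $v$. Hence, if $c$ is small, the restriction of $H_{t,Y}$ to the variables $v'$ is uniformly definite.

\emph{Step 3: local Fourier supports.} Take a smooth partition of unity $\{\eta_{\mathcal B}\}$ in $(t,Y)$, subordinate to boundedly overlapping balls $\mathcal B$ of radius
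\[
\varrho=\frac{K^3}{N\delta^2}\le K^{-3}.
\]
On $\mathcal B$, replace $\xi_1\Psi$ by its first order Taylor polynomial in $(t,Y)$ at the centre. The remainder and its derivatives at scale $\varrho$ are $O(N\delta^2\varrho^2)=O(K^3\varrho)=O(1)$. Thus $\eta_{\mathcal B}Ae^{i(\text{remainder})}$ is a bump function at scale $\varrho$, uniformly in $\zeta$.

It follows that $\eta_{\mathcal B}\mathcal Th_{\tau'}=F_{\tau'}+E_{\tau'}$. Here $\|E_{\tau'}\|_p$ is a negligible multiple of $\|h\|_2$, and the Fourier support of $F_{\tau'}$ lies within distance $K/\varrho=N\delta^2K^{-2}$ of the set of points
\[
(\Xi_0,\Xi)=\big(\xi_1\partial_t\Psi,\ \zeta+\xi_1\partial_Y\Psi\big),\qquad\zeta\in\operatorname{supp}\widehat{h_{\tau'}} .
\]
The derivatives of $\Psi$, and the form $H$ below, are evaluated at the centre of $\mathcal B$.

Write $\Xi=(\Xi_1,\overline\Xi)$, and pass to the linear coordinates $(\alpha,\sigma,\beta,\Xi_1)$ given by
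\[
(\alpha,\beta)=\frac{\overline\Xi-\Xi_1v_\tau}{\bar\xi\,\delta}\in\R^\ell\times\R^m,\qquad \sigma=\frac{\Xi_0}{\bar\xi\,\delta^2}.
\]
By \eqref{eq:radial}, \eqref{eq:H} and $\delta\le K^{-2}$, on the Fourier support of $F_{\tau'}$ we have
\[
(\alpha,\beta)=\frac{v-v_\tau}\delta+O(K^{-2}),\qquad\sigma=H(\alpha,\beta)+O(K^{-2}),
\]
for some $v$ within $O(N^{-1/2})$ of $\tau'$. Let $(\alpha',\beta')=(v_{\tau'}-v_\tau)/\delta$. The sides of $\tau'$ are $\delta/K$ and $\delta/K^2$, and both exceed $N^{-1/2}$. Therefore
\[
|\alpha-\alpha'|\lesssim K^{-1},\qquad|\beta-\beta'|\lesssim K^{-2},\qquad|\sigma-H(\alpha,\beta')|\lesssim K^{-2}.
\]
These are the hypotheses of Lemma~\ref{l:dec}, whose conclusion is invariant under linear changes of variables. Apply it, take $p$-th powers and sum over $\mathcal B$. The number of error terms is polynomial in $N$, so \eqref{eq:step} follows.

\emph{Step 4: iteration.} There are $K^{O(1)}$ boxes of level $0$, and each box of level $j_*$ contains the centres of $K^{O(1)}$ caps. We use the triangle inequality at these two ends and \eqref{eq:step} at the $j_*$ steps between them. Since $K^{j_*}\le N^{1/2}$ and $s(p)\ge0$, we obtain
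\[
\Big\|\sum_\theta\mathcal TP_\theta h\Big\|_p\lesssim_\eps N^{s(p)+C\eps}\Big(\sum_\theta\|\mathcal TP_\theta h\|_p^p\Big)^{1/p}+N^{-M}\|h\|_2 ,
\]
with $C$ independent of $\eps$.

Finally, insert in \eqref{eq:T} an $(N,N^{-1/2})$-symbol equal to $1$ on the Fourier support of $P_\theta h$, and let $e_\theta$ be the centre of $\theta$. By (S2) and (S1),
\[
|\mathcal TP_\theta h(t,g)|\le(W_\theta*|P_\theta h|)\big(\partial_\zeta\phi(t,g,e_\theta)\big),
\]
where the convolution is Euclidean and $\|W_\theta\|_1\lesssim1$. Hence $\|\mathcal TP_\theta h\|_p\lesssim\|P_\theta h\|_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:short}]
By finite propagation speed, $S(t)h=S(t)(\eta h)$ on $[0,c]\times B$. Decompose
\[
\eta h=\sum_\theta P_\theta(\eta h)+(1-\Theta(D/N))(\eta h).
\]
By Lemma~\ref{l:micro} and the energy estimate \eqref{eq:energy}, the last term contributes at most $N^{-M}\|\langle g\rangle^{-M}h\|_p$, for every $M$. By Lemma~\ref{l:parametrix}, on the first term $S(t)$ acts as the sum of two operators \eqref{eq:T}, up to an error of the same kind. Lemma~\ref{l:FIO} gives
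\[
\|S(t)h\|_{L^p([0,c]\times B)}\lesssim N^{s(p)+\eps}\Big(\sum_\theta\|P_\theta(\eta h)\|_p^p\Big)^{1/p}+N^{-M}\|\langle g\rangle^{-M}h\|_p .
\]
Apply this to each left translate $h(g_j\,\cdot)$, which has the same joint spectrum as $h$, and sum the $p$-th powers. For large $M$ we have $\sum_j\langle g_j^{-1}g\rangle^{-M}\lesssim1$, and the proposition follows.
\end{proof}

\section{Local smoothing for the wave equation: Proof of Theorem~\ref{t:main}}\label{s:wave}

Let $p_G\le p<\infty$. We first note that
\begin{equation}\label{eq:gammas}
\gamma\Big(1-\frac2p\Big)\le s(p).
\end{equation}
Indeed, \eqref{eq:gammas} is equivalent to $(n-1-2\gamma)(p-2)\ge2$. The factor $n-1-2\gamma$ equals $2d-1$ on $H$-type groups and $2d-m$ otherwise. Since $p_*-2=4/(2d-1)$, the definition of $p_G$ gives both \eqref{eq:gammas} and $p\ge p_*$.

We claim that, for real smooth $\chi$ supported in $[\frac12,2]$, for $\lambda\ge1$ and for $s>s(p)$,
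\begin{equation}\label{eq:dyadic}
\big\|e^{it\sqrt L}\chi(\sqrt L/\lambda)f\big\|_{L^p([0,c]\times G)}\lesssim\lambda^s\|f\|_p .
\end{equation}
By Hulanicki's theorem we may assume that $\lambda$ is large. We shall use the identity
\begin{equation}\label{eq:cossin}
e^{it\sqrt L}h=\cos(t\sqrt L)h+iN\frac{\sin(t\sqrt L)}{\sqrt L}\,\widetilde h,\qquad\widetilde h=N^{-1}\sqrt L\,h .
\end{equation}
If $h$ contains the factor $\chi(\sqrt L/N)$, then $\widetilde h$ has the same form with $\sigma\chi(\sigma)$ in place of $\chi(\sigma)$.

Take a dyadic partition of unity
\[
1=\psi_0(D_z/\lambda)+\sum_{k=2,4,8,\dots}\psi\big(|D_z|/(k\lambda)\big),
\]
with $\psi_0$ supported in $\{|\mu|\le2\}$ and $\psi$ in $[\frac12,2]$. Since $L\gtrsim|D_z|$, only the $O(\log\lambda)$ terms with $k\lesssim\lambda$ contribute to \eqref{eq:dyadic}.

For the first term, let $h=\chi(\sqrt L/\lambda)\psi_0(D_z/\lambda)f$. Then $\|h\|_p+\|\widetilde h\|_p\lesssim\|f\|_p$. The bound $\lambda^{s(p)+\eps}\|f\|_p$ follows from \eqref{eq:cossin}, \eqref{eq:trivial} and Proposition~\ref{p:short} with $N=\lambda$.

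For the term of index $k$, dilate by $k$ and put $N=\lambda/k\gtrsim1$. The operator becomes $M_{kt}$, and its norm from $L^p(G)$ to $L^p([0,c]\times G)$ is unchanged. Splitting $[0,ck]$ into $k$ intervals of length $c$, we get
\[
\int_0^c\|M_{kt}f\|_p^p\,dt=\frac1k\int_0^{ck}\|M_tf\|_p^p\,dt\le\sup_{0\le t_0\le ck}\big\|e^{it\sqrt L}M_{t_0}f\big\|^p_{L^p([0,c]\times G)} .
\]
For large $N$, apply \eqref{eq:cossin} and Proposition~\ref{p:short} to $h=M_{t_0}f$ and to $\widetilde h$, with $M=C_0$, and then use Proposition~\ref{p:long}. For bounded $N$, use directly the bound for $\|M_tf\|_p$ in Proposition~\ref{p:long}. In both cases, by \eqref{eq:gammas},
\[
\big\|e^{it\sqrt L}M_{t_0}f\big\|_{L^p([0,c]\times G)}\lesssim N^{s(p)+\eps}k^{\gamma(1-2/p)}\|f\|_p\lesssim\lambda^{s(p)+\eps}\|f\|_p .
\]
Summing over $k$ proves \eqref{eq:dyadic}.

By dilations, complex conjugation and a partition of unity, \eqref{eq:dyadic} is equivalent to
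\begin{equation}\label{eq:unit}
\big\|e^{it\sqrt L}\chi(\sqrt L)f\big\|_{L^p([-T,T]\times G)}\lesssim T^{s+1/p}\|f\|_p,\qquad T\ge1,\quad\chi\in C_c^\infty((0,\infty)).
\end{equation}
In particular \eqref{eq:dyadic} holds on the time interval $[-1,1]$.

Now decompose $u=\cos(t\sqrt L)u_0+\sin(t\sqrt L)L^{-1/2}v_0$ dyadically in $\sqrt L$. The low frequency part is given by smooth compactly supported functions of $L$, so it is bounded by Hulanicki's theorem. The same theorem gives $\|\widetilde\chi(\sqrt L/\lambda)f\|_p\lesssim\lambda^{-s'}\|f\|_{L^p_{s'}}$ for $\lambda\ge1$ and every real $s'$. Summing over dyadic $\lambda$ yields \eqref{eq:LS} for all $s>s(p)$. Sharpness is proved in Section~\ref{ss:sharp}. \qed

\section{The Schr\"odinger equation and spectral multipliers}\label{s:sch}

\subsection{Proof of Theorem~\ref{t:sch}}\label{ss:sch}
We show that, if \eqref{eq:unit} holds for some $s\ge0$, then \eqref{eq:LSsch} holds for every $\alpha>2s+1-\frac2p$. This is enough, because $2s(p)+1=2n(\frac12-\frac1p)$.

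Let $\chi$ be supported in $[\frac12,2]$, and let $\widetilde\chi\in C_c^\infty((\frac13,3))$ equal $1$ on that interval. Put $U(t)=e^{it\sqrt L}\chi(\sqrt L)f$ and $V(t)=e^{itL}\chi(\sqrt L)f$. By the spectral theorem,
\[
V(t)=\int\mathcal K(t,t')U(t')\,dt',\qquad\mathcal K(t,t')=\frac1{2\pi}\int e^{i(t\sigma^2-t'\sigma)}\widetilde\chi(\sigma)\,d\sigma .
\]
The operator with kernel $\mathcal K$ is bounded on $L^2(\R)$, by Plancherel's theorem and the change of variable $\sigma\mapsto\sigma^2$. Also $\|\mathcal K(t,\cdot)\|_2\lesssim1$, whence $\int_{|t'|\le10T}|\mathcal K(t,t')|\,dt'\lesssim T^{1/2}$. By interpolation, this operator maps $L^p([-10T,10T])$ to $L^p(\R)$ with norm $O(T^{1/2-1/p})$. For $|t|\le T$ and $|t'|\ge10T$, integration by parts gives $|\mathcal K(t,t')|\lesssim|t'|^{-M}$.

Apply these bounds at each point of $G$ and use \eqref{eq:unit}. We obtain
\[
\|V\|_{L^p([0,T]\times G)}\lesssim T^{s+1/2}\|f\|_p .
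\]
With $T=\lambda^2$, a dilation turns this into
\[
\|e^{itL}\chi(\sqrt L/\lambda)f\|_{L^p([0,1]\times G)}\lesssim\lambda^{2s+1-2/p}\|f\|_p .
\]
We conclude by summing over dyadic $\lambda$, as in Section~\ref{s:wave}.

\subsection{Sharpness}\label{ss:sharp}
We use the following lower bound of Martini and M\"uller \cite[Section 2]{MM16}. On every Carnot group of step two there is $F\in\cS(\R)$ such that
\begin{equation}\label{eq:MM}
\|e^{iTL}F(L)\|_{p\to p}\gtrsim T^{n|1/2-1/p|}\qquad\text{for } T\ge1,\ 1\le p\le\infty .
\end{equation}
Suppose that \eqref{eq:LSsch} holds for some $\alpha$. Increasing $\alpha$ if necessary, we may assume $\alpha>0$. Let $V(t)=e^{itL}F(L/\lambda^2)f$. In $L^p([0,1]\times G)$, the norms of $V$ and $\partial_tV$ are $O(\lambda^\alpha\|f\|_p)$ and $O(\lambda^{\alpha+2}\|f\|_p)$. The one-dimensional Sobolev inequality on $[1-\lambda^{-2},1]$ gives $\|V(1)\|_p\lesssim\lambda^{\alpha+2/p}\|f\|_p$. After a dilation, \eqref{eq:MM} with $T=\lambda^2$ forces
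\[
\alpha+\frac2p\ge2n\Big(\frac12-\frac1p\Big).
\]
This completes the proof of Theorem~\ref{t:sch}.

Suppose next that \eqref{eq:LS} holds for some $s$, which we may take nonnegative. The choice $u_0=\chi(\sqrt L/\lambda)f$, $v_0=i\sqrt Lu_0$ gives \eqref{eq:dyadic}, hence \eqref{eq:unit}. By Section~\ref{ss:sch}, \eqref{eq:LSsch} then holds for all $\alpha>2s+1-\frac2p$. Therefore $s\ge s(p)$, which completes the proof of Theorem~\ref{t:main}. \qed

\subsection{Proof of Corollary~\ref{c:mult}}
The argument is standard; compare \cite[Section 2]{MNSS26}. By duality and dilations we may take $p\ge p_G$ and $t=1$. Write
\[
F(\sqrt L)=\frac1{2\pi}\int\widehat F(t)\,e^{it\sqrt L}\widetilde\chi(\sqrt L)\,dt .
\]
By H\"older's inequality and \eqref{eq:unit}, the region $1+|t|\approx2^j$ contributes to $\|F(\sqrt L)\|_{p\to p}$ at most a constant times
\[
2^{-j\alpha}\|F\|_{H^\alpha}\cdot2^{j(1/2-1/p)}\cdot2^{j(s+1/p)} .
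\]
For $s$ close to $s(p)$, this is summable when $\alpha>s(p)+\frac12=n(\frac12-\frac1p)$. The Bochner--Riesz multiplier is the sum of a smooth compactly supported function of $L$ and a function of $\sqrt L$ supported in $[\frac12,1]$. The latter belongs to $H^\alpha$ for $\alpha<\delta+\frac12$. \qed

\appendix
\section{Two microlocal lemmas}\label{s:app}

In this appendix $H^M$ denotes the Euclidean Sobolev space.

\begin{lemma}\label{l:micro}
Let $h$ be as in Proposition~\ref{p:short}. Then for every $M$
\[
\|(1-\Theta(D/N))(\eta h)\|_{H^M}\lesssim N^{-M}\|\langle g\rangle^{-M}h\|_p .
\]
\end{lemma}

\begin{proof}
Let $\widetilde\chi\in C_c^\infty((\frac13,3))$ equal $1$ on $[\frac12,2]$. Let $\mathfrak s\in\cS(\R^n)$ be the Euclidean Fourier transform of the kernel of $\widetilde\chi(\sqrt L)$. We claim that $\mathfrak s$ vanishes to infinite order at $(\xi_0,0)$ whenever $|\xi_0|\notin\operatorname{supp}\widetilde\chi$.

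For every $j$ we can write $\widetilde\chi(\sqrt L)=(L-|\xi_0|^2)^jF_j(L)$ with $F_j\in C_c^\infty$. By Hulanicki's theorem,
\[
\mathfrak s=\big(|\xi+\tfrac i2J_\mu\partial_\xi|^2-|\xi_0|^2\big)^j\,\mathfrak s_j,\qquad\mathfrak s_j\in\cS(\R^n),
\]
where $|\cdot|^2$ denotes the sum of the squares of the components. Give weight $1$ to $\xi-\xi_0$ and weight $2$ to $\mu$. Each factor raises the weighted order of vanishing at $(\xi_0,0)$ by at least one. This proves the claim.

Let $\widetilde\psi_0\in C_c^\infty(\{|\mu|<3\})$ equal $1$ on $\{|\mu|\le2\}$. Then $h=h*\kappa$ (group convolution), where
\[
\widehat\kappa(\xi,\mu)=\mathfrak s(\xi/N,\mu/N^2)\,\widetilde\psi_0(\mu/N).
\]
On the support of $\widehat\kappa$ we have $|\mu|/N^2\le3/N$. So by the claim $\kappa=\kappa_0+\kappa_1$, where $\kappa_1$ is negligible in $\cS$, and $\widehat{\kappa_0}(N\,\cdot)$ is bounded in $C_c^\infty(\{\frac14\le|\xi|\le4,\ |\mu|\le3\})$. The term $h*\kappa_1$ satisfies the required bound. Next,
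\[
\eta(g)\,(h*\kappa_0)(g)=\int h(g')\,\eta(g)\,\kappa_0(g'^{-1}g)\,dg' .
\]
If $g'\notin5B$, the function $g\mapsto\eta(g)\kappa_0(g'^{-1}g)$ is $O(N^{-M}\langle g'\rangle^{-M})$ in $H^M$, for every $M$. If $g'=(x',z')\in5B$, the function $g\mapsto\kappa_0(g'^{-1}g)$ has Fourier support in the set where $(\xi+\frac12J_\mu x',\mu)\in\operatorname{supp}\widehat{\kappa_0}$. This set lies in $N\Gamma$ when $c$ is small. Since $\widehat\eta$ decays rapidly and $\Theta=1$ near $\Gamma$, multiplying by $\eta$ and applying $1-\Theta(D/N)$ gives a negligible function in $H^M$. Integrating in $g'$ proves the lemma.
\end{proof}

We also need a local energy estimate. If $(\partial_t^2+L)u=F$, then for some $M_0$
\begin{equation}\label{eq:energy}
\|u\|_{L^\infty([0,c]\times B)}\lesssim\|u(0)\|_{H^{M_0}(4B)}+\|\partial_tu(0)\|_{H^{M_0}(4B)}+\|F\|_{L^1([0,c];H^{M_0}(4B))} .
\end{equation}
Indeed, by finite propagation speed we may multiply the data and $F$ by $\eta$. The operators $\cos(t\sqrt L)$ and $\sin(t\sqrt L)/\sqrt L$ are bounded on $L^2$ for $|t|\le c$. They commute with the right-invariant vector fields, which span every tangent space. The Sobolev embedding then gives \eqref{eq:energy}.

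\begin{lemma}\label{l:parametrix}
Let $S(t)$ be as in Proposition~\ref{p:short} and let $M>0$. There are operators $\mathcal T_\pm$ of the form \eqref{eq:T} such that, for all $h\in L^2$,
\[
\big\|(S(t)-\mathcal T_+-\mathcal T_-)\Theta(D/N)h\big\|_{L^\infty([0,c]\times B)}\lesssim N^{-M}\|h\|_2 .
\]
\end{lemma}

\begin{proof}
This is the construction of geometric optics. For $\zeta$ near $\operatorname{supp}\Theta$, we look for an approximate solution
\[
u_\zeta=\sum_\pm e^{iN\phi_\pm(t,g,\zeta)}\sum_{j\le M'}N^{-j}A_{\pm,j}(t,g,\zeta)
\]
with initial data $(e^{iNg\cdot\zeta},0)$ or $(0,Ne^{iNg\cdot\zeta})$, according to the choice of $S(t)$. By \eqref{eq:eik}, the terms of order $N^2$ in $(\partial_t^2+L)u_\zeta$ vanish. The lower orders give transport equations for the $A_{\pm,j}$ along the vector fields
\[
\partial_t\phi_\pm\,\partial_t-\nabla_H\phi_\pm\cdot\nabla_H .
\]
These are transversal to $\{t=0\}$, since $\partial_t\phi_\pm=\pm|\xi+\frac12J_\mu x|\ne0$ there. For the same reason, the two initial conditions determine $A_{+,j}$ and $A_{-,j}$ at $t=0$ recursively.

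If $c$ is small, all these functions are smooth on $\{|t|\le2c\}\times5B$. The errors in the equation and in the data are $O(N^{M_0+2-M'})$ in $C^{M_0}$. Multiply the amplitudes by a cutoff equal to $1$ on $[0,c]\times4B\times\operatorname{supp}\Theta$, and integrate against the Fourier transform of $\Theta(D/N)h$, whose $L^1$ norm is $O(N^{n/2}\|h\|_2)$. For large $M'$, the lemma follows from \eqref{eq:energy}.
\end{proof}

\end{document}
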